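\documentclass[a4paper,12pt,oneside,openany]{book}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\noindent{\bf Proof.\/}}{\hfill$\Box$\vskip 0.08in}
\newenvironment{remark}{\vskip 0.08in\noindent{\bf Remark.\/}}{\vskip 0.08in}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\ls}{[\![}
\newcommand{\rs}{]\!]}
\newcommand{\bx}{\boxtimes}

\title{Khovanov Homology and\\ the Isotopy Problem for Slice Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
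{\large\bf Abstract}
\end{center}

Khovanov homology assigns maps to surfaces in the $4$--ball. We use these maps to prove that the smooth isotopy problem for slice disks is PSPACE--hard, already for ribbon disks which are known to be topologically isotopic. To every Boolean formula we assign a knot and a family of surfaces bounded by it, and we classify these surfaces and all of their stabilizations: the isotopy classes are the components of a graph attached to the formula. As a second application, we show that every finite ultrametric with integer values occurs as the stabilization distance on a set of topologically isotopic disks.

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

M.~Khovanov's categorification \cite{kh} of the Jones polynomial associates a chain transformation to every link cobordism. Up to sign and homotopy, this transformation is an isotopy invariant \cite{ja,ba}. The proofs rely on a theorem of J.~S.~Carter and M.~Saito \cite{cs}, by which movies of isotopic cobordisms are related by a sequence of local moves. Using E.~S.~Lee's deformation \cite{le}, J.~Rasmussen \cite{ra} extracted from these transformations a bound for the slice genus. It was extended to links by A.~Beliakova and S.~Wehrli \cite{bw}.

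Two of the themes of Wehrli's thesis \cite{we} are the calculus of movie moves and the ability of Khovanov homology to obstruct surfaces when the classical invariants vanish. They meet in the following question. {\it How hard is it to decide whether two movies present isotopic surfaces, if no topological invariant can tell the surfaces apart?}

Oriented surfaces in $B^4$ which are topologically but not smoothly isotopic were found by A.~Juh\'asz, M.~Miller and I.~Zemke \cite{jmz} and by K.~Hayden \cite{ha1}. I.~Sundberg and J.~Swann \cite{ss} distinguished slice disks by their maps on Khovanov homology, and Hayden and Sundberg \cite{hs} did so for topologically isotopic ones. G.~Guth \cite{gu} showed by means of knot Floer homology that such disks can remain distinct after any given number of stabilizations. For one stabilization, Hayden \cite{ha2} gave examples of surfaces detected by Bar--Natan homology.

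Much less is known about the decision problem. A diagram of the unknot can be untangled with polynomially many Reidemeister moves \cite{la}, while for knotted spheres of dimension at least three the isotopy problem is undecidable because of the fundamental group \cite{nw}. For links, computing the $4$--ball Euler characteristic is NP--hard \cite{mrst}. We know of no published lower bound for the smooth isotopy problem within a topological isotopy class.

Our main result is that {\it deciding whether two ribbon disks with the same boundary are smoothly isotopic is PSPACE--hard, even if they are topologically isotopic} (Theorem~\ref{thard}). Here isotopies fix the boundary. The problem stays hard under the promise that the disks are either isotopic or remain distinct after a prescribed number of stabilizations. Unless $\mathrm{NP}=\mathrm{PSPACE}$, there is therefore no polynomial bound in the theorem of Carter and Saito. We also prove that {\it the stabilization distances among finitely many topologically isotopic disks obey no law other than the ultrametric inequality} (Theorem~\ref{tultra}). The case of two disks gives examples as in Guth's theorem, with the exact value of the distance and without Floer homology.

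In Chapter~1 we fix notations and state the results which we take from the literature.

Chapter~2 is algebraic. We show that if a highly twisted band winds many times around a bundle of strands, then a full twist of the bundle has no effect on Khovanov homology in a large range of degrees.

Chapter~3 is topological. To a Boolean formula we assign a knot $K$ with one band for each literal. Every set of literals which meets all clauses determines a surface bounded by $K$, whose complement has fundamental group $\Z$. The solutions of the formula give disks.

In Chapter~4 we classify these surfaces and their stabilizations (Theorem~\ref{tclass}). A vanishing theorem allows us to cut Lee's canonical class into pieces, one for each component of a graph attached to the formula. These pieces separate the surfaces.

Chapter~5 contains the two applications.

Several ideas are borrowed. Brunnian links were used to encode clauses in \cite{mrst}, and the capped gropes of Chapter~3 are those of \cite{ct}. Our estimates for full twists follow L.~Rozansky \cite{ro1,ro2}, and the map of Lemma~\ref{leigen} is an eigenmap in the sense of B.~Elias and M.~Hogancamp \cite{eh}. Legendrian Whitehead doubles go back to L.~Rudolph \cite{ru}. Whitehead doubling was used to make the groups of disk complements cyclic in \cite{ghkp}.

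%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Khovanov homology}

In this chapter, we collect what we need about surfaces, the formal Khovanov bracket and Lee homology. Grading conventions are those of \cite{we}.

\section{Surfaces in the $4$--ball}\label{ssurfaces}

Surfaces in $B^4$ are smooth, compact, oriented and properly embedded. Their isotopies fix the boundary, and they are smooth unless we call them topological. After removing a point of $\partial B^4$, we view a surface as a cobordism from its boundary to the empty link. It is {\it ribbon} if it has a movie without births of circles. In this case the group of the boundary link maps onto the group of the surface complement.

A {\it band} of an oriented link or tangle is an embedded rectangle which meets it in exactly two opposite sides, these being antiparallel. To {\it cut} the band means to replace these two sides by the other two. This is an oriented saddle move. Up to isotopy, we may equally cut a short piece of the band, since the two halves can then be retracted.

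The {\it stabilization} of a connected surface is its connected sum with an unknotted torus. For disks $D,D'$ with the same boundary, the {\it stabilization distance} $d(D,D')$ is the least $g$ for which their $g$--fold stabilizations are isotopic (compare \cite{bs,jz}). Clearly
$$d(D,D'')\leq\max\{d(D,D'),d(D',D'')\}.$$

We use three known facts.
\begin{itemize}
\item[(T1)] Two systems of disjoint disks in $S^3$ bounded by the same unlink become isotopic when they are pushed into $B^4$ \cite{kss}.
\item[(T2)] If the complement of a connected surface has cyclic fundamental group, then the result of attaching any oriented tube is isotopic to the stabilization \cite{bo,bs}.
\item[(T3)] Two ribbon disks with the same boundary, whose complements have fundamental group $\Z$, are topologically isotopic \cite{cp}.
\end{itemize}

\section{The formal Khovanov bracket}

We work in Bar--Natan's category of dotted cobordisms over $\Q[t]$, in which two dots on one component equal $t$ and a handle equals twice a dot. The bracket of a tangle diagram $T$ is denoted by $\ls T\rs$. The symbols $[i]$ and $\{j\}$ raise the homological degree and the Jones degree. If $T$ is oriented and has $c_\pm$ crossings of sign $\pm$, then
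$$\Kh(T)=\ls T\rs[-c_-]\{c_+-2c_-\}$$
is an isotopy invariant up to graded homotopy equivalence, and it is compatible with gluing of tangles \cite{ba}. We write $TT'$ for $T$ placed on top of $T'$, and $T\bx T'$ for the two tangles side by side.

Let $\Id_c$ be the trivial braid on $c$ strands, and let $\tau_c$ be the bracket of the right--handed full twist on $c$ strands. Let $E$ be the crossingless $(2,2)$--tangle consisting of a cup and a cap. The usual simplification of a twist on two strands shows that $\tau_2^M$ is homotopic to the mapping cone $\Id_2\oplus R[1]$ of a chain transformation
\begin{equation}\label{fR}
\Id_2\longrightarrow R,\qquad
R=\bigl(E\{1\}\to E\{3\}\to\ldots\to E\{4M-1\}\bigr).
\end{equation}
Here $R$ begins in homological degree $0$, and the transformation is the saddle.

We say that a complex is {\it built from} certain complexes if it can be obtained from them by repeatedly forming termwise split extensions and passing to homotopic complexes. For instance, if $C_1\subset C$ is a termwise split subcomplex, then $C/C_1$ is built from $C$ and $C_1[-1]$.

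\section{Lee homology}\label{slee}

Let $C$ be a complex of closed diagrams. Setting $t=0$ gives a bigraded homology $H^{i,j}(C)$. Setting $t=1$ gives Lee's complex $C'$, with a decreasing filtration $\F^jC'$ by Jones degree. For $g\geq 0$ we put
$$\HC^i_g(C):=H^i(C'/\F^{2g+1}C').$$
The associated graded complex of $C'$ is the one for $t=0$. Hence
\begin{equation}\label{fgr}
H^{i,j}(C)=0\text{ for all }j\leq 2g\quad\Longrightarrow\quad\HC^i_g(C)=0.
\end{equation}

A connected surface $\Sigma$ of genus $g$ bounded by a knot $K$ induces a map $\Kh(K)'\to\Q$ of filtered degree $1-2g$. This map vanishes on $\F^{2g+1}$, and so do homotopies of the same degree. We obtain a functional
$$\phi_\Sigma:\HC^0_g(\Kh(K))\longrightarrow\Q,$$
which by \cite{ba} is an isotopy invariant of $\Sigma$ up to sign.

Let $\s_o$ be Lee's canonical cycle of an oriented link. Oriented saddles, Reidemeister moves, dots and caps send the class $[\s_o]$ to a non--zero multiple of the corresponding class \cite{ra}. Its filtered degree is $s-1$, where $s$ is the Rasmussen invariant of the link \cite{bw}.

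Recall that the Thurston--Bennequin number $\tb$ of an oriented front is its writhe minus half the number of its cusps. A right--handed braid drawn horizontally is a front without cusps. We need the following two results.

\begin{theorem}[{\cite[Theorem~1]{ng}}]\label{tng}
If a link $\mathcal L$ has a front with Thurston--Bennequin number $\tb$, then $H^{i,j}(\Kh(\mathcal L))=0$ for $j-i<\tb$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.7]{mmsw}}]\label{tmmsw}
Let $m\geq2$ be even. The closure of the right--handed full twist on $m$ strands, with half of the strands oriented in each direction, has $s=1-m$.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Twists and coils}

In this chapter, we estimate the gradings of some braid complexes. We fix an even integer $m\geq 2$ and a number $0<\e\leq 1/(m+1)$. The symbol $p(m)$ stands for a polynomial in $m$, which may change from line to line but depends on no other parameter.

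\section{A lower bound for the gradings}\label{slambda}

Put
$$\lambda(i,j):=j-(1+\e)i.$$
For a complex $C$, we write $\lambda(C)\geq a$ if $C$ is built from objects $D[i]\{j\}$, where $D$ is a crossingless diagram without circles and $\lambda(i,j)\geq a$. For closed diagrams, this implies $H^{i,j}(C)=0$ whenever $\lambda(i,j)<a$.

The complex of a single oriented crossing has $\lambda\geq-1$. When complexes are glued in the plane, their lower bounds add, except for a loss of one for each circle that has to be delooped. The loss is thus at most the number of connecting arcs.

\section{Full twists}

A {\it cup diagram} is a crossingless tangle without circles in which every bottom point is joined to a top point. {\it Cap diagrams} are their reflections. If $u$ is a cup diagram from $c-2$ to $c$ points, then
\begin{equation}\label{fpull}
\tau_c\,u\simeq u\,\tau_{c-2}\,[2c-2]\{2c\}.
\end{equation}
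Indeed, the two tangles are isotopic. If we orient the through strands upwards, the left one has $(c-1)(c-2)$ positive and $2(c-1)$ negative crossings, and the right one has $(c-2)(c-3)$ positive crossings. This gives the shift. By the choice of $\e$, we have $\lambda(2c-2,2c)\geq0$ for $c\leq m+2$.

\begin{lemma}\label{ltwist}
Let $N\geq 0$.
\begin{enumerate}
\item For $c\leq m+2$ we have $\lambda(\tau_c^N)\geq -p(m)$.
\item $\Id_m$ is built from complexes $u\,\tau_c^N\,v\,[i]\{j\}$, where $c\leq m$ is even, $u$ is a cup diagram, $v$ is a cap diagram, and $\lambda(i,j)\geq -p(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The state with only $0$--smoothings defines a projection $\tau_c^N\to\Id_c$. Let $C_{c,N}$ be its kernel. We claim that $C_{c,N}$ is built from diagrams $uv[i]\{j\}$ with fewer than $c$ through strands and with $\lambda(i,j)\geq -2c^3$.

For $N=1$, delooping the cube of resolutions gives this with the bound $-2c^2$. In general, $C_{c,N}$ is built from the kernels $\tau_c^k\,C_{c,1}$ of the projections $\tau_c^{k+1}\to\tau_c^k$. If $uv$ has $c'\leq c-2$ through strands, then by \eqref{fpull} the complex $\tau_c^k\,uv$ is homotopic to $u\,\tau_{c'}^k\,v$, with a shift on which $\lambda$ is non--negative. The claim follows by induction on $c$, because $2c^2+2(c-2)^3\leq 2c^3$.

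Part 1 is now clear. For part 2, observe that $\Id_c$ is built from $\tau_c^N$ and $C_{c,N}[-1]$. We apply this for $c=m$, then to the through strands of the diagrams in $C_{m,N}$, and so on. There are at most $m/2$ rounds, and $\Id_0=\tau_0^N$.
\end{proof}

\section{Removing a full twist}

Let $\bar\tau$ be the complex $\Kh$ of the right--handed full twist on $m$ strands, with half of the strands oriented upwards. It does not depend on which half is chosen.

\begin{lemma}\label{leigen}
There is a chain transformation $f:\bar\tau\to\Id_m$ of bidegree $(0,0)$, whose mapping cone $Q$ satisfies $vQ\simeq0$ for every cap diagram $v$ from $m$ points to no points.
\end{lemma}

\begin{proof}
Orient the strands alternately, and let $\mathcal L$ be the closure of the full twist. The complex of morphisms from $\bar\tau$ to $\Id_m$ is the complex of the mirror image $\bar{\mathcal L}$, shifted by $\{-m\}$. Hence chain transformations of bidegree $(0,0)$ correspond to those $0$--cycles in Lee's complex of $\bar{\mathcal L}$ whose terms have Jones degrees $m,m+4,m+8,\ldots$

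By Theorem~\ref{tmmsw}, the class $[\s_o]$ of $\mathcal L$ has filtered degree $-m$. So there is a cocycle $\xi$ which vanishes on $\F^{-m+2}$ and has $\xi(\s_o)\neq0$. By duality, $\xi$ is a cycle for $\bar{\mathcal L}$ lying in $\F^m$. Lee's complex splits according to the Jones degree modulo $4$, and we may assume that $\xi$ lies in one summand. If its degrees are $m+2,m+6,\ldots$, we multiply it by a dot, which changes $\xi(\s_o)$ at most by a sign. Thus $\xi$ defines a transformation $f$.

Set $t=1$, and let $X_1,\ldots,X_m$ be the dots at the bottom endpoints. As the orientations alternate, all $X_k$ act on $\s_o$ by the same sign $\eta$. Let $\pi$ be the idempotent $\prod_k(1+\eta X_k)/2$. Since $\xi(\s_o)\neq0$, the transformation $f\pi$ is not null--homotopic. By the decomposition of Lee's complex according to edge colorings (\cite[Section~2.1]{we}, \cite{bm}), the image of $\pi$ in $\bar\tau$ is homotopic to the oriented resolution, with all arcs of one color. The same holds for $\Id_m$. Any two such objects are isomorphic by a sequence of saddles, and their endomorphism ring is $\Q$. Therefore $f$ is a homotopy equivalence on the image of $\pi$.

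Now let $v$ be a cap diagram as in the lemma. It is compatible with the alternating orientation, and $v\bar\tau\simeq v$ by an isotopy. So $vf$ corresponds to an endomorphism of $v$ of degree $0$, that is, to a rational multiple of the identity. For $t=1$ it is invertible on the image of $\pi$ in $v$, which is non--zero. Hence the multiple is non--zero, and $vQ$ is contractible.
\end{proof}

\section{Coils}

Let $A_c$ be the right--handed braid on $c+2$ strands in which the last two strands travel once around the first $c$, staying parallel in the plane of the picture. We think of these two strands as a band, and call $A_c^N$ a {\it coil}. The full twist on $c+2$ strands is the product of $A_c$ and the full twists on the first $c$ and on the last two strands, and these three braids commute.

With the last two strands antiparallel, $A_c$ has $2c$ crossings of each sign. Define
$$B_c:=\Kh(A_c)\,(\Id_c\bx\tau_2),\qquad \Kh(A_c)=\ls A_c\rs[-2c]\{-2c\}.$$

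\begin{lemma}\label{lcoil}
For all $N\geq0$, we have
$$\lambda(B_m^N)\geq-p(m)\qquad\text{and}\qquad
\lambda\bigl(B_m^N\,(Q\bx\Id_2)\bigr)\geq4\e N-p(m).$$
\end{lemma}

\begin{proof}
Consider a complex $u\,\tau_c^N\,v$ as in part 2 of Lemma~\ref{ltwist}. Pulling the cups of $u$ through the coil, we get
\begin{align*}
B_m^N\,(u\,\tau_c^N\,v\bx\Id_2)
&\simeq(u\bx\Id_2)\,B_c^N\,(\tau_c^N\bx\Id_2)\,(v\bx\Id_2)\\
&\simeq(u\bx\Id_2)\,\tau_{c+2}^N\,(v\bx\Id_2)\,[-2cN]\{-2cN\}.
\end{align*}
By part 1 of Lemma~\ref{ltwist}, this complex has $\lambda\geq2c\e N-p(m)$. The first inequality follows. Now compose with $Q\bx\Id_2$, which has $\lambda\geq-p(m)$. The terms with $c=0$ become contractible by Lemma~\ref{leigen}, and all other terms have $c\geq2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{The knot of a formula}

In this chapter, we first construct a tangle on three bands which falls apart when any one band is removed. We then use one copy of it for each clause of a formula.

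\section{A capped grope}

Let $T_1\subset\R^3$ be an unknotted punctured torus, viewed as a plumbing of two untwisted annuli with cores $\alpha_1$ and $\beta$. Both cores bound compressing disks. Call the first one $\Delta_1$. Replace the second one by its connected sum with a small unknotted torus. The result is a punctured torus $T_2$ with boundary $\beta$, having cores $\alpha_2,\alpha_3$ and compressing disks $\Delta_2,\Delta_3$. Put
$$\Gamma:=T_1\cup T_2\cup\Delta_1\cup\Delta_2\cup\Delta_3,\qquad O:=\partial T_1.$$
A regular neighborhood $V$ of $T_1\cup T_2$ is a handlebody of genus three. It has meridian disks $D_1,D_2,D_3$ dual to $\alpha_1,\alpha_2,\alpha_3$, and $\partial D_i$ meets $\Gamma$ in a single point, which lies on $\Delta_i$.

Let $\N\subset V$ be a thin tubular neighborhood of $O$, and let $O^*\subset\N$ be the untwisted Whitehead double of $O$ with a positive clasp. The disks $D_1,D_2,D_3$ meet $O^*$ in $4$, $8$ and $8$ points, and the algebraic intersection numbers vanish. Let $J$ be the knot obtained from $O^*$ by $k_i$ left--handed full twists along $D_i$, for $i=1,2,3$.

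\begin{lemma}\label{lfront}
For suitable $k_1,k_2,k_3>0$, the knot $J$ has a front with $\tb=0$ in which each $\partial D_i$ is a small circle around a bundle of adjacent horizontal strands.
\end{lemma}

\begin{proof}
A strip can be attached to an oriented front as follows. Create a cusp at each of its two feet by a first Reidemeister move, and approximate its core by a Legendrian arc joining the cusps. Then replace the two cusps by two vertical copies of this arc. The first Reidemeister move has two versions, so we can make the orientations match. This operation raises $\tb$ by one, and it attaches the given strip up to a number of full twists. Each zigzag added to the arc adds a left--handed full twist. Hence, for every large $k$, we can attach the strip with $k$ left--handed full twists.

Start with the unknot with $\tb=-1$ and attach the two strips of $T_2$. This gives a front with $\tb=1$ for the image of $\beta$ under the twisting. Add a zigzag, so that $\tb=0$. Two oppositely oriented vertical copies of this front have $\tb=0$ and bound an untwisted annulus. This is the image of the annulus of $T_1$ along $\beta$, since $\beta$ has linking number zero with each $\partial D_i$. Attaching the strip along $\alpha_1$, we get a front with $\tb=1$ for the image of $O$.

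Add a zigzag again, take two vertical copies, and insert a clasp formed by two interlocking cusps. This gives a front for $J$ with $\tb=1$, and one more zigzag makes $\tb=0$. Each $\partial D_i$ encircles the vertical copies of one of the three Legendrian arcs.
\end{proof}

We fix the numbers $k_i$ and this front from now on.

\section{The clause tangle}

Let $I$ be a crossingless tangle consisting of three bands $b_1,b_2,b_3$ and one further arc $e$. Place $\Gamma\cup V$ in a small ball missing $I$. Move $I$, without touching $\Gamma$, $O^*$ or the disks $D_i$, into the following position. The band $b_i$ stays outside $V$ and runs alongside the $i$--th handle of $V$, past $\partial D_i$. The arc $e$ sends one finger into $\N$, ending next to a strand of $O^*$.

Perform the twists which turn $O^*$ into $J$, and isotope $J$ to the front of Lemma~\ref{lfront}. We may assume that $b_i$ runs horizontally just above the $i$--th bundle, and that the tip of the finger of $e$ runs horizontally just above a strand of $J$. By approximating the rest of $I$ with Legendrian arcs, we obtain one fixed front for the whole tangle.

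Given $L,N\geq1$, we modify this front in three steps.
\begin{enumerate}
\item Replace $J$ by $L$ vertical copies. The three bundles then have $4L$, $8L$ and $8L$ strands.
\item At the tip of the finger, insert the braid $\sigma_1\sigma_2\cdots\sigma_L$ on $e$ and the $L$ strands below it. This joins all copies of $J$ to $e$.
\item For each $i$, insert a coil in which $b_i$ winds $N$ times around the $i$--th bundle.
\end{enumerate}
Call the result $G^+$. The {\it clause tangle} $G=G(L,N)$ is obtained from $G^+$ by inserting $k_i$ right--handed full twists on the $i$--th bundle, next to the coil.

These twists undo the passage from $O^*$ to $J$. The $L$ copies of $J$ are $0$--framed because $\tb=0$, and twisting preserves this framing. So $G$ has the following description. The band $b_i$ winds around the $i$--th handle of $V$, and it meets $\Gamma$ only in $\Delta_i$. Inside $\N$ there is a single arc, which follows the $(L,1)$--cable of $O^*$. This arc has winding number zero in $\N$, and it becomes an unknotted arc in a ball when a $2$--handle is attached to $\N$ along the longitude $T_1\cap\partial\N$.

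\begin{lemma}\label{lclause}
\begin{enumerate}
\item The tangle $G\setminus b_i$ is isotopic to $I\setminus b_i$, by an isotopy which respects the other two bands.
\item The front $G^+$ has $\tb\geq L-C_0$, for a constant $C_0$ independent of $L$ and $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Once $b_i$ is removed, $\Delta_i$ misses the tangle. If $i=1$, compress $T_1$ along $\Delta_1$. Otherwise, compress $T_2$ along $\Delta_i$, and then $T_1$ along the resulting disk. In both cases the longitude of $\N$ bounds a disk outside $\N$ which misses the tangle. The union of $\N$ and a neighborhood of this disk is a ball meeting the tangle in an unknotted arc. So we can pull this arc out of $\N$. The remaining coils then wind around nothing and can be straightened.

2. The $L$ copies of $J$ contribute $L^2\tb(J)=0$. Their crossings with $I$ contribute zero, because $J$ has linking number zero with every strand of $I$. The coils have writhe zero, and the braid $\sigma_1\cdots\sigma_L$ contributes $L$. What remains is the fixed front of $I$.
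\end{proof}

\section{The knot and its surfaces}\label{sknot}

By a {\it formula} we mean a conjunction $\Phi$ of clauses in variables $x_1,\ldots,x_n$, where each clause is a disjunction of three literals. Literals may be repeated, so shorter clauses are allowed. We assume that no clause contains both a variable and its negation.

Let $\Lambda$ be the set of all $2n$ literals, and let $U$ be the set of all $F\subseteq\Lambda$ which meet every clause. A variable is {\it doubled} in $F$ if both of its literals lie in $F$. The {\it weight} $w(F)$ is the number of doubled variables. We identify a solution of $\Phi$ with the set of its true literals, which is an element of $U$ of weight $0$.

Let $S\subset S^3$ be a boundary connected sum of $n$ unknotted punctured tori, drawn as a disk with $2n$ untwisted strips. Label the strips of the $i$--th torus by $x_i$ and $\neg x_i$. They are bands of the unknot $\partial S$. By finger moves, we arrange that for every clause there is a disk in which the diagram looks like $I$, with $b_1,b_2,b_3$ being pieces of the bands of its three literals, and with $e$ lying on no band. Define
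$$K=K(\Phi,L,N)$$
to be the knot obtained by replacing each of these copies of $I$ by $G(L,N)$. It has one band for each literal. On every band we mark a {\it site} outside the clause tangles, where the band consists of two parallel strands.

The part of the diagram outside the clause tangles can be drawn as a front in which the sites are horizontal. Let $\nu$ be the total number of its crossings, cusps, arcs and sites. We may assume that $\nu$ is polynomial in the size of $\Phi$.

Let $K_F$ be the link obtained from $K$ by cutting the bands in $F$, and let $S_F$ be $S$ without the strips in $F$. If a clause meets $F$, then retracting a cut band removes one of the $b_i$ from its clause tangle, and by Lemma~\ref{lclause} this tangle can be replaced by $I$. Consequently:
\begin{equation}\label{fstandard}
\text{for $F\in U$, the link $K_F$ with its uncut bands is isotopic to $\partial S_F$.}
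\end{equation}

For each variable which is not doubled in $F$, choose one of its strips in $S_F$ and compress $S_F$ along the standard disk bounded by the core of that strip. The result is a union of $1+|F|-2w(F)$ disks. So $K_F$ is an unlink with this number of components, for every $F\in U$.

Define $\Sigma_F\subset B^4$ by cutting the bands in $F$ and capping off the unlink $K_F$. By (T1), it is well--defined up to isotopy. It is a connected ribbon surface of genus $w(F)$ with boundary $K$.

\begin{lemma}\label{lgroup}
For $F\in U$, the complement of $\Sigma_F$ has fundamental group $\Z$.
\end{lemma}

\begin{proof}
Call this group $\Pi$. It is a quotient of $\pi_1(S^3\setminus K)$ in which a small loop around any band in $F$ is trivial.

Consider a clause tangle, and let $b_i$ be a piece of a band in $F$. The disk $\Delta_i$ is punctured only by $b_i$, so $\alpha_i$ is trivial in $\Pi$. The curve $\beta$ is a commutator of $\alpha_2$ and $\alpha_3$, and the longitude of $\N$ is a commutator of $\alpha_1$ and $\beta$. Hence the longitude is trivial in $\Pi$. It follows that $\pi_1(\N\setminus K)\to\Pi$ factors through the group $\Z$ of an unknotted arc in a ball. Its image is therefore generated by a meridian of $K$ on $\partial\N$. Moreover, the meridian of $\N$ and the loop on $\partial\N$ around the two points of $K$ are trivial in $\Pi$, because both have linking number zero with the arc.

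Thus $\Pi$ is generated by loops outside all the solid tori $\N$, and the two curves just named are trivial for each $\N$. Killing these curves has the same effect as filling in $\N$ with a boundary--parallel arc. If we do this in every clause tangle, we obtain the unknot $\partial S$. So $\Pi$ is cyclic. Its abelianization is $\Z$, since $\Sigma_F$ is connected and oriented.
\end{proof}

\begin{lemma}\label{lstep}
Let $F\in U$ and $\ell\in\Lambda\setminus F$. If $\neg\ell\notin F$, then $\Sigma_{F\cup\{\ell\}}$ is isotopic to $\Sigma_F$. If $\neg\ell\in F$, it is isotopic to the stabilization of $\Sigma_F$.
\end{lemma}

\begin{proof}
Both surfaces begin with the saddles in $F$. Use \eqref{fstandard} to identify $K_F$ with $\partial S_F$. The rest of $\Sigma_F$ is isotopic to the pushed--in surface obtained from $S_F$ by the compressions chosen for $F$. The rest of $\Sigma_{F\cup\{\ell\}}$ consists of the strip $\ell$ and the disks bounded by $\partial S_{F\cup\{\ell\}}$. So it is isotopic to the pushed--in surface obtained from $S_F$ by the compressions chosen for $F\cup\{\ell\}$.

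If $\neg\ell\notin F$, we may choose the same compressions in both cases, using the strip $\neg\ell$. If $\neg\ell\in F$, there is one additional compression for $F$. Then $\Sigma_{F\cup\{\ell\}}$ is obtained from $\Sigma_F$ by attaching a tube, and we apply Lemma~\ref{lgroup} and (T2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Classification of the surfaces}

In this chapter, we show that Lemma~\ref{lstep} accounts for all isotopies between the surfaces $\Sigma_F$ and their stabilizations.

Let $U_g$ be the graph whose vertices are the sets $F\in U$ with $w(F)\leq g$, two sets being adjacent if one arises from the other by adding a literal. For a vertex $F$ of $U_g$, let $\Sigma_F^g$ be the surface of genus $g$ obtained by stabilizing $\Sigma_F$.

\begin{theorem}\label{tclass}
Given a formula $\Phi$, one can choose $L$ and $N$ of polynomial size, and construct $K(\Phi,L,N)$ in polynomial time, so that the following holds for all $g\geq0$. Two surfaces $\Sigma^g_F$ and $\Sigma^g_{F'}$ are smoothly isotopic if and only if $F$ and $F'$ lie in the same component of $U_g$.
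\end{theorem}

\section{A vanishing theorem}

Let $M$ be $3N$ times the number of clauses (we assume there is at least one), and let $R$ be as in \eqref{fR}. For $F\subseteq\Lambda$, let $X_F$ be the complex obtained from $\Kh(K)$ by inserting $R$ at the sites of the bands in $F$. The transformation \eqref{fR} makes the $X_F$ into a commutative cube with $X_\emptyset=\Kh(K)$.

Let $Y_F$ be the total complex of the subcube $(X_{F'})_{F'\supseteq F}$, with $X_F$ unshifted. Up to homotopy, $Y_F$ is obtained by inserting $R$ at the sites in $F$ and $\tau_2^M$ at all other sites.

\begin{theorem}\label{tvanish}
One can choose $L$ and $N$ of polynomial size so that, for all $F\notin U$,
$$H^{i,j}(Y_F)=0\qquad\text{whenever } i\geq-4n^2\text{ and }j\leq2n.$$
\end{theorem}

\begin{proof}
Put $\e:=1/(8L+1)$. Let $Z$ be the complex obtained from $\Kh(K_F)$ by inserting $\tau_2^M$ at the sites outside $F$. Then $Y_F$ is built from the complexes $Z[k]\{2k+|F|\}$ with $k\geq0$. These shifts decrease neither $j-i$ nor $\lambda(i,j)$. In the range of the theorem, both quantities are at most $10n^2$. So it suffices to show that
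\begin{equation}\label{fgoal}
H^{i,j}(Z)=0\qquad\text{whenever } j-i\leq10n^2\text{ and }\lambda(i,j)\leq10n^2.
\end{equation}

The inserted twists have $c:=2M\,|\Lambda\setminus F|$ crossings, all negative. Hence $Z=\Kh(\mathcal L)[c]\{2c\}$, where $\mathcal L$ is the link obtained by twisting the uncut bands of $K_F$. We are free to change $\mathcal L$ by isotopy. As in Section~\ref{sknot}, we replace the tangles of all clauses which meet $F$ by $I$. At least one clause tangle remains, since $F\notin U$. All bands passing through the remaining clause tangles are twisted, and we slide $N$ full twists next to each coil.

Now $Z$ is glued from the following pieces: complexes $B_m^N(\bar\tau^{k}\bx\Id_2)$ with $m\in\{4L,8L\}$ and $k\in\{k_1,k_2,k_3\}$, non--negative powers of $\tau_2$, and single crossings. The number of pieces and of connecting arcs is bounded by a polynomial in $L+\nu$, independently of $N$.

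Let $Z^+$ be the complex obtained by omitting all factors $\bar\tau$. Applying the map $f$ of Lemma~\ref{leigen} to one factor after the other, we get a sequence of chain transformations from $Z$ to $Z^+$. The mapping cone of each of them contains a piece $B_m^N(Q\bx\Id_2)$. By Lemmas~\ref{ltwist} and \ref{lcoil} and Section~\ref{slambda}, each cone has $\lambda\geq4\e N-p(L+\nu)$ for a fixed polynomial $p$. After enlarging $p$ by a constant, we conclude that
\begin{equation}\label{fcompare}
H^{i,j}(Z)\cong H^{i,j}(Z^+)\qquad\text{for }\lambda(i,j)<4\e N-p(L+\nu).
\end{equation}

We have $Z^+=\Kh(\mathcal L^+)[c]\{2c\}$, where $\mathcal L^+$ is obtained from $\mathcal L$ by replacing each remaining $G$ by $G^+$. This link is given by a front. The twists on the bands contribute $-c$ to its Thurston--Bennequin number. Each $G^+$ contributes at least $L-C_0$ by Lemma~\ref{lclause}. Everything else contributes at least a constant multiple of $-\nu$. So $\tb\geq-c+L-C_1\nu$ for a constant $C_1$, and Theorem~\ref{tng} gives
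\begin{equation}\label{fng}
H^{i,j}(Z^+)=0\qquad\text{for }j-i<L-C_1\nu.
\end{equation}
Choose first the least $L$ with $L>10n^2+C_1\nu$, and then the least $N$ with $4\e N>10n^2+p(L+\nu)$. Then \eqref{fcompare} and \eqref{fng} imply \eqref{fgoal}.
\end{proof}

We keep these values of $L$ and $N$. The diagram of $K$ then has polynomial size.

\section{Gluing homology classes}

Fix $g\leq n$. For $F\in U$, the link $K_F$ is an unlink with $1+|F|-2w(F)$ components. The homology of $\Kh(K_F)\{|F|\}$ therefore lies in homological degree $0$ and in Jones degrees at least $2w(F)-1$. Since $X_F$ is built from shifts of this complex by $[k]\{2k\}$ with $k\geq0$, we obtain from \eqref{fgr}:
\begin{equation}\label{fU}
\text{for $F\in U$,}\quad \HC^i_g(X_F)=0\quad\text{if $i<0$ or $w(F)>g$.}
\end{equation}

Call a family of classes $v_F\in\HC^0_g(X_F)$ {\it compatible} if the maps of the cube send $v_F$ to $v_{F'}$ whenever $F\subseteq F'$.

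\begin{lemma}\label{lglue}
Every compatible family indexed by $U$ extends to a compatible family indexed by all subsets of $\Lambda$.
\end{lemma}

\begin{proof}
We construct $v_F$ by descending induction on $|F|$. At the same time, we prove that
\begin{equation}\label{fneg}
\HC^i_g(X_F)=0\qquad\text{for }-2n|F|\leq i<0.
\end{equation}
For $F\in U$, and in particular for $F=\Lambda$, the class $v_F$ is given and \eqref{fneg} follows from \eqref{fU}.

Let $F\notin U$. The subcube above $F$ yields a spectral sequence
$$E_1^{k,i}=\bigoplus_{F'\supseteq F,\ |F'\setminus F|=k}\HC^i_g(X_{F'})\quad\Longrightarrow\quad\HC^{k+i}_g(Y_F),$$
with $0\leq k\leq2n$. By Theorem~\ref{tvanish} and \eqref{fgr}, its limit vanishes in total degrees at least $-4n^2$. By induction, $E_1^{k,i}=0$ for $k\geq1$ and $-2n|F|-2n\leq i<0$.

The differential $d_r$ has bidegree $(r,1-r)$. So for $-2n|F|\leq i<0$ the group $E_1^{0,i}$ survives to the limit, which proves \eqref{fneg}. Likewise $E_2^{1,0}$ survives, and hence it is zero. The classes $v_{F\cup\{\ell\}}$ are compatible, so they define a cycle in $E_1^{1,0}$. This cycle is the image of a class $v_F\in E_1^{0,0}$, as required.
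\end{proof}

\section{Proof of the classification}

\noindent{\bf Proof of Theorem~\ref{tclass}.}
If $F$ and $F'$ are adjacent in $U_g$, then $\Sigma^g_F$ and $\Sigma^g_{F'}$ are isotopic by Lemma~\ref{lstep}. This proves one direction. It also settles the case $g\geq n$, in which every vertex of $U_g$ is connected to $\Lambda$.

Let $g<n$. The canonical cycle $\s_o$ of $K$ defines a class in $\HC^0_g(X_\emptyset)$. Denote its image in $\HC^0_g(X_F)$ by $y_F$. Given a component $\Omega$ of $U_g$, put
$$v_F:=\begin{cases}y_F&\text{if }F\in\Omega,\\0&\text{if }F\in U\setminus\Omega.\end{cases}$$
This family is compatible. Indeed, let $F\subseteq F'$ be elements of $U$. If $w(F')>g$, then $\HC^0_g(X_{F'})=0$ by \eqref{fU}. If $w(F')\leq g$, then $F$ and $F'$ lie in the same component of $U_g$. By Lemma~\ref{lglue}, there is a class $v\in\HC^0_g(\Kh(K))$ which maps to $v_F$ for all $F\in U$.

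Let $F$ be a vertex of $U_g$. The map induced by the saddles in $F$ factors as
$$X_\emptyset\longrightarrow X_F\longrightarrow\Kh(K_F)\{|F|\},$$
where the second arrow projects each copy of $R$ to its first term. Hence $\phi_{\Sigma_F^g}$ factors through $\HC^0_g(X_F)$. It is non--zero on $[\s_o]$ by Section~\ref{slee}, since it is a composition of oriented saddles, Reidemeister moves, handles and caps, and a handle is twice a dot. Therefore
$$\phi_{\Sigma^g_F}(v)\neq0\quad\Longleftrightarrow\quad F\in\Omega.$$
As $\phi_\Sigma$ is an isotopy invariant up to sign, no $\Sigma^g_F$ with $F\in\Omega$ is isotopic to a $\Sigma^g_{F'}$ with $F'\notin\Omega$.
\hfill$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Applications}

In this chapter, we apply Theorem~\ref{tclass} to the ribbon disks $\Sigma_a$, where $a$ is a solution of $\Phi$. By Lemma~\ref{lgroup} and (T3), all of these disks are topologically isotopic.

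\section{Distances between solutions}

Assign to every variable $x$ a positive integer $k_x$, its {\it cost}. The cost of $F\subseteq\Lambda$ is the sum of the costs of its doubled variables. For solutions $a$ and $b$, let $\delta(a,b)$ be the least $g$ such that one can pass from $a$ to $b$, adding or removing one literal at a time, through elements of $U$ of cost at most $g$. If all costs are $1$, Theorem~\ref{tclass} says that $d(\Sigma_a,\Sigma_b)=\delta(a,b)$.

We have $\delta(a,b)=0$ if and only if $a$ and $b$ are {\it connected}, meaning that they are joined by a sequence of solutions in which one variable changes at each step. Indeed, if two solutions differ in one variable, then their intersection lies in $U$, because no clause contains both literals of that variable. Conversely, all assignments which contain a given $F\in U$ of weight $0$ are solutions, and they are connected to each other.

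\begin{lemma}\label{lcost}
Given $\Phi$ and costs $k_x$, one can construct a knot, and for each solution $a$ a ribbon disk $D_a$ bounded by it, such that the $D_a$ are topologically isotopic and $d(D_a,D_b)=\delta(a,b)$. The knot and each disk can be found in time polynomial in the size of $\Phi$ and in $\sum k_x$.
\end{lemma}

\begin{proof}
We define a new formula $\Phi'$, in which all costs are $1$. For each of the two literals $\ell$ of a variable $x$, it has variables $y_{\ell,p}$ with $1\leq p\leq k_x$. Its clauses are
$$y_{\ell_1,p_1}\vee y_{\ell_2,p_2}\vee y_{\ell_3,p_3}\qquad\text{and}\qquad\neg y_{x,p}\vee\neg y_{\neg x,q},$$
for all clauses $\ell_1\vee\ell_2\vee\ell_3$ and variables $x$ of $\Phi$ and all values of the indices. Let $U'$ be the set $U$ for $\Phi'$.

For $F\in U$, let $F^\sharp\in U'$ consist of all $y_{\ell,p}$ with $\ell\in F$, all $\neg y_{\ell,p}$ with $\ell\notin F$, and all $\neg y_{x,p}$ with $x$ doubled in $F$. The weight of $F^\sharp$ is the cost of $F$, and $a^\sharp$ is a solution if $a$ is one.

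We can pass from $F^\sharp$ to $(F\cup\{\ell\})^\sharp$ within $U'$, without exceeding the weight of the latter set. If $\neg\ell\notin F$, we change the $y_{\ell,p}$ from false to true one after the other. If $\ell=x$ and $\neg x\in F$, we add the literals $y_{x,p}$. If $\ell=\neg x$ and $x\in F$, we first add the literals $\neg y_{x,p}$ and then change the $y_{\neg x,p}$ from false to true. Hence $\delta(a^\sharp,b^\sharp)\leq\delta(a,b)$.

For $F'\in U'$, let $F'_\flat$ be the set of all $\ell$ such that $y_{\ell,p}\in F'$ for every $p$. The clauses of the first kind show that $F'_\flat\in U$. Suppose that $x$ is doubled in $F'_\flat$. By the clauses of the second kind, $F'$ contains all $\neg y_{x,p}$ or all $\neg y_{\neg x,q}$. So at least $k_x$ of the variables belonging to $x$ are doubled in $F'$. The cost of $F'_\flat$ is thus at most $w(F')$. Since $F'\mapsto F'_\flat$ takes paths to paths and $a^\sharp$ to $a$, we get $\delta(a,b)\leq\delta(a^\sharp,b^\sharp)$.

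Now apply Theorem~\ref{tclass} to $\Phi'$, and put $D_a:=\Sigma_{a^\sharp}$.
\end{proof}

\section{The isotopy problem}

We present a ribbon disk by a diagram of its boundary, together with bands whose cutting yields an unlink.

\begin{theorem}\label{thard}
It is PSPACE--hard to decide whether two ribbon disks $D,D'$ with the same boundary are smoothly isotopic. This remains true if the input includes a positive integer $k$ in unary notation, and if it is promised that
\begin{enumerate}
\item $D$ and $D'$ are topologically isotopic, and
\item either $d(D,D')=0$ or $d(D,D')\geq k$.
\end{enumerate}
\end{theorem}

\begin{proof}
P.~Gopalan, P.~Kolaitis, E.~Maneva and C.~Papadimitriou \cite{gkmp} proved that the following problem is PSPACE--complete: given a formula with clauses of at most three literals and two solutions $a,b$, decide whether $a$ and $b$ are connected. Clauses which contain a variable and its negation can be deleted. Give every variable the cost $k$, and apply Lemma~\ref{lcost}. If $a$ and $b$ are connected, then $d(D_a,D_b)=0$. Otherwise every path from $a$ to $b$ doubles some variable, and $d(D_a,D_b)\geq k$.
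\end{proof}

The theorem also holds if the disks are presented by movies. To write down a movie for $\Sigma_F$, we only need Reidemeister moves for the isotopy \eqref{fstandard}. It consists of retractions of bands and fingers, and of the isotopies of Lemma~\ref{lclause}. The latter are obtained from three fixed isotopies by cabling and by carrying the coils along, followed by the straightening of the coils. So the moves can be listed in polynomial time.

\begin{corollary}
Assume $\mathrm{NP}\neq\mathrm{PSPACE}$, and encode movies so that a single Carter--Saito move can be checked in polynomial time. Then the total size of a shortest sequence of moves between two movies of isotopic ribbon disks is not bounded by any polynomial in the size of the two movies. This holds even for disks whose complements have fundamental group $\Z$.
\end{corollary}

\begin{proof}
Otherwise such sequences would be certificates of polynomial size for a PSPACE--hard problem.
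\end{proof}

\begin{remark}
Theorem~\ref{thard} is only a lower bound. We do not know whether the problem is decidable. Our proof also makes essential use of the convention that isotopies fix the boundary.
\end{remark}

\section{Stabilization distance}

\begin{theorem}\label{tultra}
Let $\rho$ be a metric with integer values on $\{1,\ldots,r\}$ which satisfies $\rho(i,l)\leq\max\{\rho(i,j),\rho(j,l)\}$. Then there is a knot which bounds topologically isotopic ribbon disks $D_1,\ldots,D_r$ with $d(D_i,D_j)=\rho(i,j)$ for all $i,j$.
\end{theorem}

\begin{proof}
Take variables $z_1,\ldots,z_r$, $u_0,\ldots,u_r$ and $e_{ij}$ for $i<j$, with the clauses
$$u_0,\qquad\neg u_r,\qquad\neg u_{i-1}\vee z_i\vee u_i,\qquad\neg z_i\vee e_{ij},\qquad\neg z_j\vee\neg e_{ij}.$$
Give $e_{ij}$ the cost $\rho(i,j)$, and give the other variables a cost larger than all values of $\rho$. Let $a_i$ be the solution whose true variables are $z_i$, the $u_l$ with $l<i$, and the $e_{iq}$ with $q>i$. By Lemma~\ref{lcost}, it suffices to show that $\delta(a_i,a_j)=\rho(i,j)$ for $i<j$.

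Starting from $a_i$, give the variables $e_{pq}$ with $i\notin\{p,q\}$ their values in $a_j$. Then double $e_{ij}$. Make $z_j$ true, make $u_{j-1},\ldots,u_i$ true in this order, and make $z_i$ false. Finally, give the remaining $e_{pq}$ their values in $a_j$. This path stays in $U$ and doubles only $e_{ij}$. So $\delta(a_i,a_j)\leq\rho(i,j)$.

Conversely, consider a path from $a_i$ to $a_j$ through sets of cost at most $g\leq\rho(i,j)$. No $z_l$ or $u_l$ is doubled along it. By the first three kinds of clauses, every set $F$ on the path contains some $z_l$. Hence the set
$$P(F):=\{l:\neg z_l\notin F\}$$
is non--empty. If $p<q$ both lie in $P(F)$, then $e_{pq}$ is doubled in $F$, and so $\rho(p,q)\leq g$. The sets $P(F)$ of two consecutive members of the path are nested. Since $P(a_i)=\{i\}$ and $P(a_j)=\{j\}$, the ultrametric inequality gives $\rho(i,j)\leq g$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
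\end{document}
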